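\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title[Moduli spaces of metrics with positive isotropic curvature]{Path-connectedness and non-contractibility of the moduli spaces of metrics with positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PIC}{\mathrm{PIC}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cyl}{g_{\mathrm{cyl}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\begin{abstract}
We show that the moduli space of metrics with positive isotropic curvature on an arbitrary compact four-manifold is empty or path-connected. The same holds in every dimension $n\geq5$, where for $n=8$ we assume that the fundamental group is virtually torsion-free. In every dimension $n\geq 4$ there are manifolds whose moduli space is nonempty and not contractible.
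\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a compact connected smooth $n$-manifold without boundary. Once the manifolds carrying a given curvature condition are known, the next question is whether two metrics with that condition can be deformed into each other. For positive scalar curvature on orientable three-manifolds, Marques \cite{Mar} showed that they can, up to a diffeomorphism. Bamler and Kleiner \cite{BK2} later showed that the space of such metrics is contractible.

For $n\geq4$, a parallel role is played by positive isotropic curvature (PIC), a condition due to Micallef and Moore \cite{MM}. Compact four-manifolds with PIC were classified by Hamilton \cite{Ha97}, Chen--Zhu \cite{CZ} and Chen--Tang--Zhu \cite{CTZ}: they are the connected sums of isometric quotients of $S^4$ and $S^3\times\R$. In the absence of incompressible space forms, the classification was extended to $n\geq12$ by Brendle \cite{Br}, and then to all dimensions by Z.~Chen \cite{Ch}, Cho \cite{Cho}, Chow--Wang \cite{CW} and Brendle--Tsiamis \cite{BT}. Incompressible space forms in high dimensions are treated by H.~Huang \cite{Hu1,Hu2}.

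Let $\PIC(M)$ be the space of PIC metrics on $M$, with the $C^\infty$ topology. B.-L.~Chen and X.-T.~Huang \cite{CH} proved that $\PIC(M)/\Diff(M)$ is path-connected when $M$ is $S^4$, an orientable quotient of $S^3\times\R$, or a connected sum of products $S^3/\Gamma_i\times S^1$ with each $\Gamma_i$ trivial or non-cyclic. This leaves open the sums involving a lens space or a twisted bundle, and all non-orientable manifolds. Our first result removes every restriction.

\begin{thm}\label{t1}
For every compact four-manifold $M$, orientable or not, the moduli space $\PIC(M)/\Diff(M)$ is empty or path-connected.
\end{thm}

The method is not tied to dimension four.

\begin{thm}\label{t2}
Let $M$ be a compact manifold of dimension $n\geq5$. If $n=8$, assume that $\pi_1(M)$ has a torsion-free subgroup of finite index. Then $\PIC(M)/\Diff(M)$ is empty or path-connected.
\end{thm}

We have not removed the assumption for $n=8$. It is used only in Lemma \ref{cover}, and it would follow from Gromov's conjecture that compact PIC manifolds have virtually free fundamental groups. Theorem \ref{t1} uses only published results, whereas Theorem \ref{t2} also uses recent preprints, as specified in Section \ref{s5}.

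Haslhofer \cite{Has} suggested that the moduli space of PIC metrics might always be empty or contractible. For the quotient by $\Diff(M)$ this is not the case, so the theorems above cannot be strengthened in that way.

\begin{thm}\label{t3}
For all $n\geq4$ and $m\geq2$ there is a compact orientable $n$-manifold $M$ such that
\[\dim H_{2j}\big(\PIC(M)/\Diff(M);\mathbb{Q}\big)\geq\binom{m}{2j}\qquad\text{for all }j\geq 0.\]
\end{thm}

Two PIC metrics are called \emph{isotopic} if they lie in the same path component of $\PIC(M)$. As in \cite{Mar} and \cite{CH}, path-connectedness is proved in two steps. The first deforms a given metric to a \emph{canonical} one, that is, to a geometric connected sum of round orbifolds (see Section \ref{s4}).

\begin{thm}\label{t4}
Let $M$ be as in Theorem \ref{t1} or Theorem \ref{t2}. Every metric in $\PIC(M)$ is isotopic to a canonical metric.
\end{thm}

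For $n=4$ this is essentially \cite[Theorem 1.2]{CH}. We give one proof for all dimensions, using a singular Ricci flow on a finite cover.

The second step compares two canonical metrics on the same manifold. This is the obstacle pointed out at the end of \cite{CH}, and it is the main subject of this paper. The fundamental group does not determine the summands, as $L(7,1)\times S^1$ and $L(7,2)\times S^1$ show. We prove that each punctured summand of one decomposition embeds in a summand of the other. A theorem of Atiyah, Bott and Milnor then identifies their two-sided cross-sections. A non-orientable summand may also have one-sided cross-sections, and these are identified by a transfer argument for Whitehead torsion. Finally we join the holonomy representations of the two summands by a path. This step works for every $n\geq4$, with no assumption on $\pi_1(M)$.

The paper is arranged as follows. Section \ref{s2} sets up connected sums of PIC orbifolds, and Section \ref{s3} shows that they undo surgery. Canonical metrics are defined in Section \ref{s4}. Section \ref{s5} describes the high curvature part of a singular Ricci flow, and Section \ref{s6} proves Theorem \ref{t4}. Section \ref{s7} establishes the rigidity of the summands. Theorems \ref{t1} and \ref{t2} are proved in Section \ref{s8}, and Theorem \ref{t3} in Section \ref{s9}.

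\section{Preliminaries and connected sums}\label{s2}

\subsection{Isotropic curvature and conformal changes}
We always take $n\geq4$. A metric has PIC if
\[I_g=R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0\]
on all orthonormal four-frames. We write $R$ for the scalar curvature, $d\theta^2$ for the unit round metric on $S^{n-1}$ and its quotients, and $\cyl=ds^2+d\theta^2$. The metric $\cyl$ has PIC, and so does any metric with positive curvature operator.

Two compact PIC orbifolds are \emph{equivalent}, written $X\sim X'$, if some diffeomorphism $X\to X'$ pulls the second metric back to one isotopic to the first. The fibers of a smooth bundle over an interval with a fiberwise PIC metric are equivalent. For Theorems \ref{t1} and \ref{t2} we must show that any two PIC metrics on $M$ are equivalent.

If $\hat g=e^{2\phi}g$, then, with $\odot$ the Kulkarni--Nomizu product,
\begin{equation}\label{conf}
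e^{-2\phi}\Rm_{\hat g}=\Rm_g-\big(\nabla^2\phi-d\phi\otimes d\phi+\tfrac12|d\phi|^2g\big)\odot g .
\end{equation}
Hence, on corresponding four-frames spanning a subspace $E$,
\begin{equation}\label{iso}
e^{2\phi}I_{\hat g}=I_g-2\operatorname{tr}_E\nabla^2\phi+2\big|d\phi|_E\big|^2-4|d\phi|^2 .
\end{equation}
The right side is concave in $\phi$. The path $e^{2\mu\phi}g$, $\mu\in[0,1]$, therefore proves the following extension of \cite[Proposition 4.1]{CH}.

\begin{lem}\label{convex}
Two conformal PIC metrics on a compact orbifold are isotopic.
\end{lem}

\subsection{Round orbifolds}
A \emph{round orbifold} is a quotient $S^n/G$, with $G\subset O(n+1)$ finite, that has at most isolated singularities. An orthogonal representation $V$ of a finite group is \emph{free} if the action on the unit sphere $S(V)$ is free. The next lemma is known (see \cite[Section 5]{CTZ} and \cite[Section 2]{Hu1}).

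\begin{lem}\label{round}
If a round orbifold $S^n/G$ has a singular point, then there is a $G$-invariant splitting $\R^{n+1}=V\oplus\R$ with $V$ free. The singular points are the images of the two poles.
\end{lem}

\begin{proof}
Each nontrivial element fixes at most a line, and we must show that only one line occurs. Two involutions fixing different lines would have a nontrivial product fixing a subspace of dimension $n-1$. So if some involution fixes a line $\ell$, it is the only such involution, and $\ell$ is $G$-invariant. If $\gamma\neq1$ fixed another line, then $\gamma^2$ would fix a plane, and $\gamma$ would be a second such involution.

Otherwise all point stabilizers have odd order. They act freely on $S^{n-1}$, so $n$ is even. Then $G^+=G\cap SO(n+1)$ contains all stabilizers, and each of its nontrivial elements fixes exactly two points. Counting gives $\sum_i(1-1/m_i)=2-2/|G^+|$, where the $m_i\geq3$ are the orders of the stabilizers of the singular $G^+$-orbits. This forces two orbits with $m_1=m_2=|G^+|$.
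\end{proof}

\subsection{The Micallef--Wang sum}\label{s2.3}
We use an explicit form of the construction of Micallef and Wang \cite{MW}. Let $(X,g)$ be a compact, possibly disconnected, PIC orbifold with isolated singularities. Let $p\neq p'$ be points of $X$, and let $\iota:S^{n-1}/\Gamma_p\to S^{n-1}/\Gamma_{p'}$ be an isometry between their spaces of directions. Let $r$ be the distance to $\{p,p'\}$. Fix a cutoff function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put
\[g_a=\big(1+a\chi(r/r_0)/r\big)^2g .\]

On $\{r\leq r_0\}$ we have $\phi=\log(1+a/r)$. With $\alpha=a/(a+r)$, this gives $\phi'=-\alpha/r$ and $\phi''=\alpha(2-\alpha)/r^2$. Also $\nabla^2r=(g-dr^2)/r+O(r)$. Writing $c=\big|dr|_E\big|^2\in[0,1]$, we find that the right side of \eqref{iso} equals
\[I_g+\frac{\alpha}{r^2}\big(8-4\alpha-c(6-4\alpha)\big)+O(\alpha)\ \geq\ I_g+\alpha\Big(\frac2{r^2}-C\Big),\]
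with $C$ independent of $a$. This is positive if $r_0$ is small. On $\{r\geq r_0\}$ we have $g_a\to g$ as $a\to0$. So $g_a$ has PIC for small $a$.

In the coordinate $s=-\log r$, the metric $g_a$ tends smoothly to $a^2\cyl$ as $s\to\infty$. For large $L$ we can therefore interpolate from $g_a$ to $a^2\cyl$ on $\{L\leq s\leq L+1\}$, using $\chi$, and keep PIC. Discard $\{s>L+2\}$ and identify the two boundary slices by $\iota$. We call the result the \emph{M-W sum} of $X$ at $(p,p',\iota)$.

The successive thresholds for $r_0$, $a$ and $L$ are uniform on compact families of data. Hence, as in \cite[Section 2.4]{CH}:

\begin{prop}\label{sum}
The equivalence class of the M-W sum is independent of the parameters, and is constant along paths of data $(g,p,p',\iota)$. Sums at disjoint pairs of points can be performed in any order.
\end{prop}

\section{Surgery}\label{s3}

An \emph{$\epsilon$-neck} in a Riemannian orbifold is an embedded $S^{n-1}/\Gamma\times[-4,4]$, with $\Gamma\subset O(n)$ finite, on which $\|\lambda^{-2}g-\cyl\|_{C^2}<\epsilon$ for some $\lambda>0$. Its \emph{central slice} is $\{s=0\}$.

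Fix a smooth function $f$ with $f=0$ for $s\leq0$ and $f''>0$ for $s>0$, such that $f'=e^{-1/s}$ on $(0,1]$ and $f'=\tanh s$ on $[2,\infty)$. By \eqref{conf}, the curvature operator of $e^{-2f}\cyl$ has eigenvalues $e^{2f}f''$ and $e^{2f}(1-f'^2)$, so it is positive for $s>0$. For $s\geq2$ the metric is round, and it closes up at $s=\infty$ with one point, the \emph{tip}.

Following Hamilton \cite{Ha97}, we \emph{cap} the side $\{s\leq0\}$ of a neck by attaching $S^{n-1}/\Gamma\times[0,\infty)$ and the tip, with the metric
\[\hat g=e^{-2f}\big(\chi(s)g+(1-\chi(s))\lambda^2\cyl\big).\]
If $K$ is a compact domain bounded by the central slices of disjoint necks, we write $\widehat K$ for $K$ with all its boundary components capped.

\begin{prop}[cf.\ {\cite[Proposition 5.1]{CH}}]\label{cap}
Let $\epsilon$ be small, depending only on $n$. Then the cap has PIC. If the neck has positive curvature operator, so does the cap.
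\end{prop}

\begin{proof}
Take $\lambda=1$. On $\{0\leq s\leq2\}$ the metric $\hat g$ is $O(\epsilon)$-close in $C^2$ to $e^{-2f}\cyl$. This proves the first claim. It also proves the second on $\{s\geq s_0\}$, for any fixed $s_0>0$.

For $0<s\leq s_0<1$ we have $f'=s^2f''$. If $\eta$ is a unit bivector and $b=|\nabla s\,\lrcorner\,\eta|^2$, then \eqref{conf} gives
\begin{align*}
e^{2f}\Rm_{\hat g}(\eta,\eta)&=\Rm_g(\eta,\eta)+f''\,(b+O(s^2)),\\
\Rm_g(\eta,\eta)&=1-b+O(\epsilon).
\end{align*}
Take $s_0$ small. If $b\geq\frac12$, both terms in the first line are positive. If $b\leq\frac12$, the first is at least $\frac14$ and dominates the second.
\end{proof}

In the next two lemmas $X$ is a compact PIC orbifold with isolated singularities. The first goes back to \cite{Mar} and \cite[Lemma 5.5]{CH}.

\begin{lem}\label{cut}
Let $\epsilon$ be small, depending only on $n$. Cut $X$ along the central slice of an $\epsilon$-neck and cap both sides. Then $X$ is equivalent to an M-W sum of the resulting orbifold at the two tips.
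\end{lem}

\begin{proof}
By linear interpolation with a cutoff, deform $g$ inside the neck until it equals $\lambda^2\cyl$ on $\{|s|\leq3\}$. The neck remains an $O(\epsilon)$-neck throughout. By Propositions \ref{cap} and \ref{sum}, it suffices to treat the deformed metric.

Now form the sum using the identity of $S^{n-1}/\Gamma$. The effect is to insert a warped product $d\sigma^2+\omega(\sigma)^2d\theta^2$ at the central slice. The result is conformal to $X$ with a product cylinder inserted there. Apply Lemma \ref{convex}, and then shorten the cylinder.
\end{proof}

\begin{lem}\label{absorb}
Let $\Gamma\subset O(n)$ act on $S^n$ fixing the poles. An M-W sum joining a point $p\in X$ to a pole of $S^n/\Gamma$ is equivalent to $X$.
\end{lem}

\begin{proof}
In normal coordinates $x$ at $p$, put $g^\mu=(1-\mu)g+\mu|dx|^2$. With the notation of Section \ref{s2.3}, define a metric $h_\mu$ on $X$ as follows. It equals $g_a$ outside $\{s\geq L\}$. It interpolates from $g_a$ to $a^2r^{-2}g^\mu$ on $\{L\leq s\leq L+1\}$. It equals $a^2e^{-2f(s-L-1)}r^{-2}g^\mu$ on $\{s\geq L+1\}$.

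The metric $h_\mu$ is smooth at $p$. In the coordinates $e^Lx$, its restriction to $\{r\leq e^{-L}\}$ converges smoothly to a capped cylinder as $L\to\infty$, uniformly in $\mu\in[0,1]$. So all $h_\mu$ have PIC when $L$ is large. The metric $h_0$ is conformal to $g$. The metric $h_1$ is conformal to the M-W sum, since both close up the same cylindrical end by a rotationally symmetric disc. Lemma \ref{convex} finishes the proof.
\end{proof}

\section{Standard manifolds and canonical metrics}\label{s4}

A metric is \emph{canonical} if it is obtained from a finite disjoint union of round orbifolds by M-W sums at finitely many disjoint pairs of points. Let $\cC$ be the class of PIC orbifolds equivalent to canonical ones, including the empty orbifold. It is closed under disjoint unions. By Proposition \ref{sum} it is also closed under M-W sums: regular points can be moved away from the earlier necks, and singular points already lie away from them.

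A \emph{standard manifold} is a compact Riemannian manifold of one of the following types:
\begin{itemize}
\item[(I)] $S^n/G$ with $G\neq1$;
\item[(II)] $(S^{n-1}\times\R)/G$, where the kernel $\Gamma$ of the action of $G$ on $\R$ is nontrivial.
\end{itemize}
In type (II), $G/\Gamma$ is infinite cyclic or infinite dihedral. So $\Gamma$ is the largest finite normal subgroup of $G$.

Let $Q_+=S^{n-1}\times S^1$, and let $Q_-$ be the mapping torus of a reflection of $S^{n-1}$, both with the metric $\cyl$. By Lemma \ref{convex}, the M-W sum of $S^n$ at its two poles is equivalent to $Q_+$ or $Q_-$, according to the component of $\iota$. We write $\#$ for an M-W sum joining two connected manifolds.

\begin{prop}\label{decomp}
Every connected manifold in $\cC$ is equivalent to a sum
\begin{equation}\label{star}
S^n\#P_1\#\cdots\#P_k\#Q_1\#\cdots\#Q_h ,
\end{equation}
where the $P_i$ are standard, each $Q_j$ is $Q_+$ or $Q_-$, and every summand is attached to the sphere.
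\end{prop}

\begin{proof}
First perform the sums at singular points. All singular points are used, since the result is a manifold. By Lemma \ref{round}, each component produced in this way is locally a warped product $d\sigma^2+\omega^2d\theta^2$. The radius $\omega$ of the slices is globally defined, and the generic slice is $S^{n-1}/\Gamma$ with $\Gamma\neq1$. Dividing the metric by $\omega^2$ gives a manifold of type (II), which is equivalent to the component by Lemma \ref{convex}. The untouched components are spheres or of type (I).

Now start from a sphere, which is allowed by Lemma \ref{absorb}, and perform the remaining sums one at a time. If a sum adds a new component, move its attaching point to the sphere. If that component is itself a sphere, omit it by Lemma \ref{absorb}. If a sum joins two points of the manifold $N$ already built, replace $N$ by $N\#S^n$ and move the two points to the poles of the new sphere. The result is $N\#Q_\pm$.
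\end{proof}

\begin{lem}\label{orient}
Let $N,N'$ be compact connected PIC manifolds.
\begin{itemize}
\item[(a)] If both are oriented, the oriented equivalence class of the oriented sum $N\#N'$ depends only on those of $N$ and $N'$.
\item[(b)] If $N$ is non-orientable, the class of $N\#N'$ depends only on those of $N$ and $N'$. Moreover $N\#Q_+\sim N\#Q_-$.
\end{itemize}
\end{lem}

\begin{proof}
In each case the space of admissible data $(p,p',\iota)$ is connected; in (b) this is because the frame bundle of $N$ is connected. So Proposition \ref{sum} applies. By the end of the previous proof, both $N\#Q_+$ and $N\#Q_-$ are equivalent to sums of $N$ with itself at two points. In case (b) the data for these sums again form a connected space.
\end{proof}

\section{Singular Ricci flow and canonical neighborhoods}\label{s5}

\subsection{Singular Ricci flow}
A \emph{Ricci flow spacetime} \cite{KL} is an $(n+1)$-manifold $\cM$ with a submersion $t:\cM\to[0,\infty)$, a vector field $\partial_t$ with $\partial_tt=1$, and metrics $g$ on the time slices $\cM_t$, such that $\partial\cM=\cM_0$ and $\mathcal L_{\partial_t}g=-2\Ric$. By an \emph{incompressible space form} we mean an embedded $\pi_1$-injective $S^{n-1}/\Gamma$ with $\Gamma\neq1$.

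We call \emph{models} the round sphere, the round cylinder, the Bryant soliton, and the time slices of Perelman's ancient oval on $S^n$. Each is a warped product $d\sigma^2+\omega(\sigma)^2d\theta^2$, closed up by at most two poles. All but the cylinder have positive curvature operator. For all but the sphere, isometries permute the level sets of $\sigma$. The end of the Bryant soliton is asymptotically cylindrical at the curvature scale.

We quote the following result.

\begin{thm}\label{flow}
Let $(M,g)$ be a compact PIC manifold of dimension $n\geq4$ with no incompressible space form. There is a Ricci flow spacetime $\cM$ with $\cM_0=(M,g)$ and the following properties.
\begin{itemize}
\item[(a)] The time slices have PIC and are empty for large $t$. The sets $\{R\leq\Lambda\}\subset\cM$ are compact.
\item[(b)] If $R(x_j)\to\infty$, then a subsequence of $(\cM_{t(x_j)},R(x_j)g,x_j)$ converges smoothly to a finite quotient of a model.
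\item[(c)] The action of the isometry group of $(M,g)$ extends to $\cM$, preserving $t$, $\partial_t$ and $g$.
\end{itemize}
\end{thm}

This is the singular Ricci flow of Kleiner and Lott, a limit of Ricci flows with surgery whose surgery scales tend to zero. For $n=4$ it is constructed in \cite[Appendix A]{KL} from \cite{Ha97,CZ}. In higher dimensions the same limit is taken for Brendle's flow with surgery, as recorded in \cite[Section 1]{Has} and \cite[Section 6]{Li}. That flow was built in \cite{Br} for $n\geq12$. The restriction came from the pinching estimate, and the preprints \cite{Ch,Cho,BT} remove it. Part (b) is the canonical neighborhood property together with the classification of $\kappa$-solutions \cite{BN,BDNS}. Part (c) follows from Haslhofer's uniqueness theorem \cite[Theorem 1.1]{Has}, which extends \cite{BK1}.

\begin{lem}\label{cover}
Let $M$ be as in Theorem \ref{t1} or \ref{t2}, with $\PIC(M)\neq\emptyset$. Then some finite regular cover of $M$ has no incompressible space form.
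\end{lem}

\begin{proof}
This is clear if $\pi=\pi_1(M)$ is virtually torsion-free, as we assume for $n=8$. The group $\pi$ is virtually free for $n=4$ by \cite[Corollary 1]{CTZ}, for $n=6$ by \cite{CW}, and for $n\geq10$ by \cite[Corollary 1.2]{Hu1} and its extension to $n\geq9$ in the introduction of \cite{Hu1}.

So let $n$ be odd. In an orientable cover, an incompressible space form is a one-sided $\mathbb{RP}^{n-1}$. It gives a summand $\mathbb{RP}^n$, and hence a free factor $\Z_2$ of the fundamental group. By Dunwoody's theorem \cite{Du}, $\pi$ acts cocompactly and without inversions on a tree, with finite or one-ended vertex stabilizers $\pi_v$. The finite stabilizers meet only finitely many conjugacy classes. So there is an orientation-preserving normal subgroup $\pi'$ of finite index omitting each of their elements that is nontrivial in some finite quotient of $\pi$.

Suppose that $z$ generates a free factor $\Z_2$ of $\pi'$. It fixes a vertex $v$. The group $\pi'\cap\pi_v$ is freely indecomposable and contains $z$, so it equals $\langle z\rangle$. Thus $\pi_v$ is finite. But $z$ is nontrivial in a finite quotient of $\pi'$, hence in one of $\pi$. This contradicts the choice of $\pi'$.
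\end{proof}

\subsection{The high curvature region}
Fix $M$ as in Lemma \ref{cover} and $g\in\PIC(M)$. Apply Theorem \ref{flow} to the cover, and divide by the finite deck group. We obtain a spacetime $\cX$ with $\cX_0=(M,g)$ that satisfies (a). Its time slices are orbifolds, whose singularities are not assumed to be isolated.

Property (b) also holds for $\cX$, with limits $N/H$, where $N$ is a model and $H$ is a finite group of isometries. Indeed, along a subsequence, the deck transformations moving a lift of $x_j$ by a bounded rescaled distance form a subgroup. Its action converges, and the comparison maps can be made equivariant by the center of mass construction \cite{GK}.

Fix $\epsilon=\epsilon(n)$ so small that Proposition \ref{cap} and Lemma \ref{cut} hold for $2\epsilon$-necks. We also require that on a $2\epsilon$-neck, $R$ varies by a factor less than $2$, and the least eigenvalue of $\Ric$ is simple with eigenline transverse to the slices.

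A \emph{neck system} in $\cX_t$ is a maximal family of pairwise disjoint $\epsilon$-necks. Every disjoint family extends to one. A neck system is locally finite. For by (a), the necks meeting a compact set lie in a larger compact set, and they contain disjoint balls of a definite radius. The \emph{pieces} of the system are the closures of the components of the complement of the central slices.

\begin{prop}\label{piece}
There is $\Lambda>0$ such that, for any $t$ and any neck system in $\cX_t$, each piece $Y$ meeting $\{R>\Lambda\}$ is compact and is one of the following:
\begin{itemize}
\item[(i)] a component of $\cX_t$;
\item[(ii)] a disc $D^n/\Gamma$;
\item[(iii)] a tube $S^{n-1}/\Gamma\times[-1,1]$;
\item[(iv)] a folded tube $(S^{n-1}\times[-1,1])/A$, where $A\subset O(n)\times O(1)$ is finite and exchanges the two boundary spheres.
\end{itemize}
If $Y$ has isolated singularities, then $\widehat Y$ is equivalent to a round orbifold.
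\end{prop}

\begin{proof}
Consider pieces $Y_j\subset\cX_{t_j}$ and points $x_j\in Y_j$ with $R(x_j)\to\infty$. It suffices to prove the conclusions along a subsequence. Rescale, pass to a limit $N/H$, and regard its compact subsets as subsets of $\cX_{t_j}$. For large $j$, the $\epsilon$-necks meeting a fixed compact set lie in a larger fixed compact set and are $2\epsilon$-necks of $N/H$.

In a model, a simple eigenline of $\Ric$ can occur only away from the poles, and it is spanned by $\partial_\sigma$. So the preimage in $N$ of the central slice of a $2\epsilon$-neck is a compact hypersurface transverse to $\partial_\sigma$. Each of its components covers $S^{n-1}$, and is therefore a graph $\sigma=u(\theta)$. In particular the slice, being two-sided, separates $N/H$.

If $N$ is noncompact, choose an $\epsilon/2$-neck far out in each end of $N/H$. By maximality it meets a neck of the $j$-th system, whose central slice then separates $x_j$ from that end. So in all cases $Y_j$ and its boundary necks lie in a fixed compact set $Z\subset N/H$. A component of the preimage of $Y_j$ is all of $N$, a disc bounded by one graph, or the region between two graphs. Straightening the graphs along the $\sigma$-lines and dividing by the stabilizer gives (i)--(iv).

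On $Z$ there are metrics of positive curvature operator arbitrarily $C^2$-close to the limit metric. If $N$ is not the cylinder, take the limit metric itself. On the cylinder, multiply $\omega$ by $\cos(\delta\sigma)$, where $\delta$ is small and $\{\sigma=0\}$ is $H$-invariant. Deform the $j$-th metric linearly to such a metric. For large $j$ the path has PIC, and the boundary necks remain $2\epsilon$-necks. By Proposition \ref{cap}, $\widehat Y_j$ is equivalent to an orbifold with positive curvature operator.

The description above shows that $\widehat Y_j$ is a finite quotient of a compact manifold. On that manifold the normalized Ricci flow preserves the group action and converges to constant curvature \cite{Ha86,BW}.
\end{proof}

\section{Proof of Theorem \ref{t4}}\label{s6}

We follow the flow by means of compact domains bounded by necks, in the spirit of the comparison domains of \cite{BK1}. Fix $\Lambda$ as in Proposition \ref{piece}.

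A \emph{truncation} at time $t$ is a compact domain $K\subset\cX_t$ whose interior contains $\cX_t\cap\{R\leq\Lambda\}$, together with disjoint $\epsilon$-necks whose central slices form $\partial K$. It may be empty or disconnected. It is \emph{reduced} if each of its components meets $\{R\leq\Lambda\}$. Reduced truncations exist at every time: all pieces of a neck system are compact, and we may take the union of those meeting $\{R\leq\Lambda\}$.

For a set $K$ in a time slice, let $K(t)\subset\cX_t$ be its image under the flow of $\partial_t$, when this is defined. If $K$ is a truncation at time $t_0$, then $K(t)$ is a truncation for all $t$ near $t_0$, since $\{R\leq\Lambda\}$ is compact. If $K$ has isolated singularities, then also $\widehat{K(t)}\sim\widehat K$.

\begin{lem}\label{compare}
Let $K\subset K'$ be truncations at the same time, with isolated singularities and with disjoint boundary necks. If $\widehat K\in\cC$, then $\widehat{K'}\in\cC$.
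\end{lem}

\begin{proof}
Extend the boundary necks to a neck system. By Lemma \ref{cut}, $\widehat{K'}$ is equivalent to an M-W sum of $\widehat K$ and the capped pieces of $K'$ outside $K$. These pieces lie in $\{R>\Lambda\}$, so Proposition \ref{piece} applies to them.
\end{proof}

\begin{lem}\label{forward}
Let $K$ be a truncation at time $t_0$ with isolated singularities. Assume that no component of $\cX_{t_0}\setminus K$ adjacent to $K$ has compact closure. Then the following holds for all $t>t_0$ close to $t_0$. Every reduced truncation $K'$ at time $t$ has isolated singularities, and $\widehat{K'}\in\cC$ implies $\widehat K\in\cC$.
\end{lem}

\begin{proof}
Take $t$ so that $K(t')$ is a truncation for all $t'\in[t_0,t]$. Let $\Omega$ be the union of the components of $\cX_t$ meeting $K(t)$. Since $K'$ is reduced, $K'\subset\Omega$. Extend the boundary necks of $K(t)$ to a neck system. By Proposition \ref{piece}, the closure $E$ of a component of $\Omega\setminus K(t)$ is a chain of pieces starting at $\partial K(t)$. It consists of infinitely many tubes, or of finitely many tubes followed by a disc, a folded tube, or another component of $\partial K(t)$.

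\textbf{Claim.} If $E$ is compact, the chain ends in a disc.

Among finite chains, this case is characterized by the following property: $\partial E$ is connected, and $\pi_1(\partial E)\to\pi_1(E)$ is onto, for the orbifold fundamental groups. So it suffices to prove it for some $E(t')$.

Flow $E$ backward. It cannot survive to time $t_0$, by the assumption on $K$. By property (a), $R$ is therefore unbounded on the sets $E(t')$, $t'>t_0$. For large $j$, let $t_j<t$ be the latest time at which the maximum of $R$ on $E(t_j)$ equals $j$. At a maximum point $x_j$ we have
\[\Delta R+2|\Ric|^2=\partial_tR\leq0 .\]
Thus a rescaled limit at $x_j$ is not a quotient of the cylinder. Since $R$ is bounded on the boundary necks of $E(t_j)$, these necks recede to infinity and the limit is noncompact. So it is a quotient of the Bryant soliton.

For large $j$, then, $E(t_j)$ contains a disc $D^n/\Gamma$ bounded by the central slice of an $\epsilon$-neck, far from $\partial E(t_j)$. Extend this neck and the boundary necks of $K(t_j)$ to a neck system. The disc is a final segment of the resulting chain $E(t_j)$, and it is preceded only by tubes. This proves the Claim.

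So $\Omega$ is obtained from $K(t)$ by attaching tubes and discs. The boundary slices of $K(t)$ are manifolds, so all the groups $\Gamma$ involved act freely on $S^{n-1}$. Hence $\Omega$, and with it $K'$, has isolated singularities.

Let $K''$ consist of $K(t)$, the finite chains, and long initial segments of the infinite chains. Choose them so that $K''$ contains $K'$, and the boundary necks of $K'$ and $K''$ are disjoint. If $\widehat{K'}\in\cC$, then $\widehat{K''}\in\cC$ by Lemma \ref{compare}.

If $Y$ is a tube or a disc, then $\widehat Y\sim S^n/G$, and the local group at a tip maps onto $G=\pi_1(\widehat Y)$. So $G$ fixes a pole lying over that tip. Applying Lemmas \ref{cut} and \ref{absorb} to one piece at a time gives $\widehat{K''}\sim\widehat{K(t)}\sim\widehat K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Let $\mathcal A(t)$ be the following assertion: every reduced truncation $K$ at time $t$ has isolated singularities, and $\widehat K\in\cC$ implies $(M,g)\in\cC$. Lemma \ref{compare}, with $K'=M$, gives $\mathcal A(0)$.

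Suppose that $t_0>0$ and that $\mathcal A(t)$ holds for $t<t_0$. Let $K$ be a reduced truncation at time $t_0$. On each component of $K$, the minimum of $R$ is at most $\Lambda$. It is attained at an interior point, where $\partial_tR>0$. So $K(t)$ is reduced for $t$ slightly less than $t_0$, and $\mathcal A(t_0)$ follows.

Suppose next that $\mathcal A(t_0)$ holds. Take a reduced truncation at time $t_0$, and add to it the adjacent complementary components with compact closure. The result is a reduced truncation to which Lemma \ref{forward} applies. So $\mathcal A(t)$ holds for all $t>t_0$ close to $t_0$.

Hence $\mathcal A(t)$ holds for all $t$. For large $t$ the slice $\cX_t$ is empty, and the empty truncation gives $(M,g)\in\cC$.
\end{proof}

\section{Rigidity of standard manifolds}\label{s7}

\subsection{Free representations}
We use five classical facts.
\begin{itemize}
\item[(F1)] (Atiyah--Bott--Milnor \cite[Theorem 7.27]{AB}.) If a finite group acts smoothly on a homology sphere with two fixed points, and freely elsewhere, then the tangent representations at the two points are isomorphic.
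\item[(F2)] (Franz--de Rham \cite[\S30]{Co}.) Let $V,V'$ be free representations of a finite cyclic group $C$, of even dimension at least $4$. If an equivariant map $S(V)\to S(V')$ induces a simple homotopy equivalence of the quotients, then $V\cong V'$.
\item[(F3)] The Whitehead group of a finite cyclic group is torsion-free, and that of the trivial group is zero \cite[\S11]{Co}.
\item[(F4)] Let $V,V'$ be free representations of a finite group $A$, of the same even dimension. The degrees of two equivariant maps $S(V)\to S(V')$ are congruent modulo $|A|$. Maps of equal degree are equivariantly homotopic \cite[II.4]{tD}.
\item[(F5)] If $|\Gamma|>2$, the commuting algebra of an irreducible free real representation of $\Gamma$ is $\mathbb C$ or $\mathbb H$ \cite[\S7.2]{Wo}.
\end{itemize}

Recall that in a free representation a group of order at most $2$ acts by $\pm1$. For a larger group the dimension is even and the action preserves orientation.

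\begin{lem}\label{degree}
Let $V\cong V'$ be free representations of a finite group $A$.
\begin{itemize}
\item[(a)] If there is an equivariant map $S(V)\to S(V')$ of degree $d=\pm1$, then there is an equivariant linear isometry of degree $d$.
\item[(b)] The centralizer of $A$ in $SO(V)$ is connected.
\end{itemize}
\end{lem}

\begin{proof}
If $|A|\leq2$, every linear isometry is equivariant, and both claims are clear. Let $|A|>2$. Then (a) follows from (F4), since $1\not\equiv-1$ modulo $|A|$. By (F5), the centralizer in $O(V)$ is a product of unitary and compact symplectic groups, which gives (b).
\end{proof}

For trivial $w$, the next proposition is the Atiyah--Bott--Milnor theorem on $h$-cobordant space forms. The case of nontrivial $w$ handles one-sided cross-sections. Related torsion arguments occur in the study of non-linear similarity \cite{CSSW}.

\begin{prop}\label{rigid}
Let $V,V'$ be free $n$-dimensional representations of a finite group $A$. Let $A$ act on $\R$ through a character $w:A\to\{\pm1\}$. Suppose that $j:S(V)\to S(V')\times\R$ is an equivariant smooth embedding and a homotopy equivalence. Then there is an equivariant linear isometry $S(V)\to S(V')$ with the same degree as $j$.
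\end{prop}

\begin{proof}
By Lemma \ref{degree}(a), it suffices to show that $V\cong V'$. We may assume $|A|>2$. Then $n$ is even and $\Gamma=\ker w$ is nontrivial.

The hypersurface $\Sigma=j(S(V))$ is homologically nontrivial, so it separates the two ends. For large $T$ it divides $U=S(V')\times[-T,T]$ into two parts $U_\pm$. They are preserved by $\Gamma$ and exchanged by $A\setminus\Gamma$. By excision,
\[H_*(U_+,\Sigma)\oplus H_*(U_-,\Sigma)=H_*(U,\Sigma)=0 .\]
So attaching the unit discs of $V$ and $V'$ to $U_+$ produces a homology sphere. On it $\Gamma$ acts with two fixed points, and freely elsewhere. By (F1), $V\cong V'$ as representations of $\Gamma$.

Now let $\gamma\in A\setminus\Gamma$, and put $C=\langle\gamma\rangle$ and $C_0=C\cap\Gamma$. The embedding $j$ and the projection induce a homotopy equivalence $q:S(V)/C\to S(V')/C$. The projection of the interval bundle $U/C$ onto $S(V')/C$ is simple. So the Whitehead torsion $\tau(q)$ is that of the complex
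\[C_*(U,\Sigma)=\Z[C]\otimes_{\Z[C_0]}C_*(U_+,\Sigma),\]
formed from a smooth triangulation of $(U/C,\Sigma/C)$. Thus $\tau(q)=\operatorname{ind}u$ for some $u\in\mathrm{Wh}(C_0)$.

The lift $q_0:S(V)/C_0\to S(V')/C_0$ has torsion $\operatorname{res}\operatorname{ind}u$. This equals $2u$, because $C$ is abelian and $C_0$ has index two. On the other hand $V\cong V'$ over $C_0$, so $q_0$ is homotopic to an isometry by Lemma \ref{degree}(a) and (F4). Hence $2u=0$, and $u=0$ by (F3). So $q$ is simple, and (F2) gives $V\cong V'$ over $C$.

The characters of $V$ and $V'$ therefore agree on all of $A$.
\end{proof}

\subsection{Deforming standard manifolds}
We write $P^\circ$ for $P$ minus the interior of a smoothly embedded disc.

\begin{prop}\label{std}
Let $P,P'$ be standard manifolds. Suppose that a smooth embedding $e:P^\circ\to P'$ induces an isomorphism of fundamental groups. Then $P\sim P'$. If $P$ and $P'$ are oriented and $e$ preserves orientation, then the equivalence can be chosen to preserve orientation.
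\end{prop}

\begin{proof}
Let $D'$ be the closure of $P'\setminus e(P^\circ)$. By van Kampen's theorem it is simply connected, so it lifts to the universal cover of $P'$, which is an open subset of $S^n$. There it is bounded by a sphere. So $D'$ is acyclic by Alexander duality, and hence contractible. Therefore $e$ extends to a homotopy equivalence $F:P\to P'$ sending the missing disc into $D'$.

Use $F$ to identify both fundamental groups with one group $G$. Let $\tilde F$ be the equivariant lift of $F$ to the universal covers.

\textbf{Case 1: $G$ is finite.} If $n$ is even, both manifolds are $\mathbb{RP}^n$. Let $n$ be odd, and write $P=S(W)/G$ and $P'=S(W')/G$. By the sum formula for torsion \cite[\S23]{Co}, $\tau(F)$ comes from the trivial group, so it vanishes. The lifts of $F$ to finite covers are then also simple. By (F2), $W$ and $W'$ are isomorphic over every cyclic subgroup of $G$, and hence over $G$. Lemma \ref{degree}(a) gives an isometry $P\to P'$ with the same degree as $F$.

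\textbf{Case 2: $G$ is infinite.} Write the two actions on $S^{n-1}\times\R$ as
\[(\rho,\beta),\ (\rho',\beta'):G\to O(n)\times\mathrm{Isom}(\R).\]
Both $\beta$ and $\beta'$ have kernel $\Gamma$, the largest finite normal subgroup. The map $\tilde F$ is a proper homotopy equivalence. After conjugating the second action by reflections, we may assume that $\tilde F$ preserves each end and induces the identity on $H_{n-1}$. Then $\det\rho=\det\rho'$, and $\beta,\beta'$ have the same linear part $w$. In the oriented case, one orientation of the cylinder now induces the given orientations of both $P$ and $P'$.

Either $G=\Gamma\rtimes\langle\gamma\rangle$ with $\gamma$ of infinite order, or $G=A*_\Gamma B$. In the second case $A$ and $B$ are the stabilizers of two adjacent reflection points of $\beta$. Choose a slice $S^{n-1}\times\{s\}$ in the first case, and take the two slices preserved by $A$ and $B$ in the second. By the disc theorem \cite{Pa}, we may assume that the missing disc of $P^\circ$ avoids the images of these slices. Then $\tilde F$ embeds each of them. By Proposition \ref{rigid}, the restrictions of $\rho$ and $\rho'$ to $\Gamma$, and in the second case to each of $A$ and $B$, are conjugate by elements of $SO(n)$.

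Let $Z$ be the centralizer of $\rho(\Gamma)$ in $SO(n)$. It is connected by Lemma \ref{degree}(b). We construct a smooth path $\rho_\mu$ of representations from $\rho$ to $\rho'$.

In the first case, conjugate $\rho'$ within $SO(n)$ so that it agrees with $\rho$ on $\Gamma$. Then $z=\rho(\gamma)^{-1}\rho'(\gamma)$ lies in $Z$. Take a path $z_\mu$ in $Z$ from $1$ to $z$. Put $\rho_\mu=\rho$ on $\Gamma$, and $\rho_\mu(\gamma)=\rho(\gamma)z_\mu$.

In the second case, conjugate $\rho'$ within $SO(n)$ so that it agrees with $\rho$ on $A$. Then $\rho'=z\rho z^{-1}$ on $B$ for some $z\in SO(n)$, and $z\in Z$ because $\Gamma\subset A\cap B$. With $z_\mu$ as before, put $\rho_\mu=\rho$ on $A$ and $\rho_\mu=z_\mu\rho z_\mu^{-1}$ on $B$.

In both cases put $\beta_\mu=(1-\mu)\beta+\mu\beta'$. This is an isometric action on $\R$ with linear part $w$. An element of $\ker w\setminus\Gamma$ translates in the same direction under $\beta$ and $\beta'$, because $\tilde F$ preserves the ends. So $\beta_\mu$ is proper and cocompact, uniformly in $\mu$. Every finite subgroup of $G$ is conjugate into $\Gamma$, $A$ or $B$, and so acts freely on $S^{n-1}$ through $\rho_\mu$. Hence the actions $(\rho_\mu,\beta_\mu)$ are free.

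Their quotients, with the metric $\cyl$, form a smooth bundle over $[0,1]$ with end fibers $P$ and $P'$. In the oriented case this bundle is oriented. This proves the proposition.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{s8}

\begin{thm}\label{unique}
Let $n\geq4$. Two connected manifolds in $\cC$ that are diffeomorphic are equivalent.
\end{thm}

\begin{lem}\label{embed}
Let $M$ be a sum of the form \eqref{star}, and let $M_i\to M$ be the cover corresponding to $\pi_1(P_i^\circ)$. Then there is a smooth embedding $M_i\to P_i$ which is the identity on the lifted copy of $P_i^\circ$.
\end{lem}

\begin{proof}
Cut $M_i$ along the preimages of the connected sum spheres, and call the resulting parts blocks. One block is $P_i^\circ$. It carries the whole fundamental group, so the blocks are arranged in a tree, and all the others are simply connected. Each of the others is therefore $S^n$, or $S^n$ minus two points, with a locally finite family of open discs removed. The gluing maps are the boundary values of parametrizations of these discs.

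By the disc theorem, the complement of the interior of a parametrized disc in $S^n$ is a disc with the same boundary parametrization. So each block can be placed inside the hole of the preceding block to which it is attached. Doing this outward from $P_i^\circ$ gives the embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
By Proposition \ref{decomp}, we may take the two manifolds $M$ and $M'$ in the form \eqref{star}. We mark the data of $M'$ with primes. Let $\Theta:M\to M'$ be a diffeomorphism. In the orientable case, orient both manifolds so that $\Theta$ preserves orientation.

The group $\pi_1(M)$ is the free product of the groups $\pi_1(P_i)$ and a free group of rank $h$. Each $\pi_1(P_i)$ has a nontrivial finite normal subgroup, so it is freely indecomposable and not infinite cyclic. As in \cite[Theorem 8.1]{CH}, we apply Kurosh's uniqueness theorem. It gives $k=k'$ and $h=h'$, and after reordering, $\Theta_*\pi_1(P_i^\circ)$ is conjugate to $\pi_1(P_i'^\circ)$.

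Hence $\Theta|_{P_i^\circ}$ lifts to an embedding in the cover $M_i'$. Lemma \ref{embed} turns it into an embedding $P_i^\circ\to P_i'$ which induces an isomorphism of fundamental groups. It preserves orientation in the orientable case. By Proposition \ref{std}, $P_i\sim P_i'$, compatibly with these orientations.

If $M$ is orientable, all $Q_j$ and $Q_j'$ equal $Q_+$, which has an orientation-reversing isometry. Lemma \ref{orient}(a) gives $M\sim M'$.

If $M$ is not orientable, then either some $P_i\sim P_i'$ is non-orientable, or both sums contain a copy of $Q_-$. Build both sums starting from this common summand, adding the others one at a time. By Lemma \ref{orient}(b), no step depends on the gluing data or on the signs of the remaining $Q_\pm$. So again $M\sim M'$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
Let $g,g'\in\PIC(M)$. By Theorem \ref{t4}, both $(M,g)$ and $(M,g')$ lie in $\cC$. By Theorem \ref{unique}, $g$ is isotopic to a pullback of $g'$. The isotopy projects to a path joining their classes in $\PIC(M)/\Diff(M)$.
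\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s9}

We move distinct summands around a handle, and show that their positions can be read off from any metric.

Choose distinct primes $p_0,\dots,p_m$, and let $C_i$ be cyclic of order $p_i$. For odd $n$, let $P_i$ be a lens space $S^n/C_i$. For even $n$, let $P_i=S^{n-1}/C_i\times S^1$. Put $G_i=\pi_1(P_i)$ and
\[M=(S^{n-1}\times\R/\Z)\#P_0\#\cdots\#P_m,\qquad\pi=\pi_1(M)=\Z*G_0*\cdots*G_m .\]
Let $\xi:\pi\to\Z$ be the projection onto the first factor. Every subgroup of order $p_i$ in $\pi$ is conjugate to $C_i$, and the normalizer of $C_i$ is $G_i$. So automorphisms of $\pi$ preserve the conjugacy classes of $C_i$ and $G_i$, and they preserve $\xi$ up to sign.

\textbf{Step 1: a map out of the moduli space.} Let $g$ be a metric on $M$. By Hodge theory there is a harmonic function $u$ on the universal cover $\tilde M$ with $u(\gamma x)=u(x)+\xi(\gamma)$. It is unique up to a constant, and it descends to each $\tilde M/G_i$.

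The positive function
\[d_i(x)=\max_{\gamma\in C_i}\operatorname{dist}(x,\gamma x)\]
also descends to $\tilde M/G_i$, and it is proper there. Indeed, write $x=\gamma y$ with $y$ in a compact fundamental domain. A bound on $d_i(x)$ leaves finitely many possibilities for $\gamma^{-1}C_i\gamma$, and hence for the coset $G_i\gamma$.

Let $\nu_i$ be the probability measure on $\tilde M/G_i$ whose density is proportional to $\max\{2\min d_i-d_i,0\}$, and put $t_i=\int u\,d\nu_i$. Replacing $C_i$ by a conjugate changes $t_i$ by an integer. With $\T^m=(\R/\Z)^m$, define
\[\Phi(g)=\pm(t_1-t_0,\dots,t_m-t_0)\in\T^m/\{\pm1\}.\]
This is continuous in $g$, since nearby metrics are uniformly bi-Lipschitz and so the supports of the $\nu_i$ stay in a compact set. By the remarks on automorphisms of $\pi$, it is invariant under $\Diff(M)$. So $\Phi$ is defined on $\PIC(M)/\Diff(M)$.

\textbf{Step 2: a map into the moduli space.} Fix distinct points $\theta_0,\dots,\theta_m$ of $S^{n-1}$. For $\tau\in\T^m$, put $\tau_0=0$ and attach $P_i$ at $(\theta_i,\tau_i)$ by an M-W sum. Use a fixed point of $P_i$, gluing isometries transported by the circle action, and parameters independent of $\tau$. The manifolds $M_\tau$ so obtained form a smooth bundle over $\T^m$ with a fiberwise PIC metric. This defines a continuous map $\Psi:\T^m\to\PIC(M)/\Diff(M)$.

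\textbf{Step 3: the composition.} Collapse each $P_i^\circ$ to its attaching point, and project to $\R/\Z$. This gives a continuous family of maps $M_\tau\to\R/\Z$. Let $u'$ be a real-valued lift to the universal cover, and fix the sign of $\xi$ so that $u$ and $u'$ have the same periods. Let $\nu_i'$ be the Dirac measure at a fixed point of the lifted copy of $P_i^\circ$ in $\tilde M_\tau/G_i$.

In the definition of $t_i$, replace $u$ by $(1-\mu)u+\mu u'$ and $\nu_i$ by $(1-\mu)\nu_i+\mu\nu_i'$. The differences $t_i-t_0$ remain well defined modulo $\Z$, and they are continuous in $(\tau,\mu)$. For $\mu=1$ they equal $\tau_i$. So $\Phi\circ\Psi$ is homotopic to the quotient map $\T^m\to\T^m/\{\pm1\}$.

The quotient map is onto in rational homology, and $H_{2j}(\T^m/\{\pm1\};\mathbb Q)$ has dimension $\binom m{2j}$. Hence $\Phi$ is onto in rational homology, and Theorem \ref{t3} follows. \qed

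\begin{thebibliography}{99}

\bibitem{AB} M. F. Atiyah and R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes II. Applications}, Ann. of Math. 88 (1968).

\bibitem{BK1} R. Bamler and B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. 228 (2022).

\bibitem{BK2} R. Bamler and B. Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.

\bibitem{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).

\bibitem{Br} S. Brendle, \emph{Ricci flow with surgery on manifolds with positive isotropic curvature}, Ann. of Math. 190 (2019).

\bibitem{BDNS} S. Brendle, P. Daskalopoulos, K. Naff and N. Sesum, \emph{Uniqueness of compact ancient solutions to the higher-dimensional Ricci flow}, J. Reine Angew. Math. 795 (2023).

\bibitem{BN} S. Brendle and K. Naff, \emph{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol. 27 (2023).

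\bibitem{BT} S. Brendle and R. Tsiamis, \emph{Ricci flow on manifolds with positive isotropic curvature in all dimensions}, arXiv:2610.02325.

\bibitem{CSSW} S. Cappell, J. Shaneson, M. Steinberger and J. West, \emph{Nonlinear similarity begins in dimension six}, Amer. J. Math. 111 (1989).

\bibitem{CH} B.-L. Chen and X.-T. Huang, \emph{Path-connectedness of the moduli spaces of metrics with positive isotropic curvature on four-manifolds}, arXiv:1401.0405.

\bibitem{CTZ} B.-L. Chen, S.-H. Tang and X.-P. Zhu, \emph{Complete classification of compact four-manifolds with positive isotropic curvature}, J. Differential Geom. 91 (2012).

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Ricci flow with surgery on four-manifolds with positive isotropic curvature}, J. Differential Geom. 74 (2006).

\bibitem{Ch} Z. Chen, \emph{Manifolds with positive isotropic curvature of dimension at least nine}, arXiv:2410.21078.

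\bibitem{Cho} J. H. Cho, \emph{Pinching cones for positive isotropic curvature in dimensions seven and eight}, arXiv:2608.26598.

\bibitem{CW} T.-K. A. Chow and Y. Wang, \emph{Minimal two-spheres and manifolds with positive isotropic curvature}, arXiv:2609.06910.

\bibitem{Co} M. M. Cohen, \emph{A Course in Simple-Homotopy Theory}, Springer, 1973.

\bibitem{tD} T. tom Dieck, \emph{Transformation Groups}, de Gruyter, 1987.

\bibitem{Du} M. J. Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. 81 (1985).

\bibitem{GK} K. Grove and H. Karcher, \emph{How to conjugate $C^1$-close group actions}, Math. Z. 132 (1973).

\bibitem{Ha86} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem{Ha97} R. Hamilton, \emph{Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. 5 (1997).

\bibitem{Has} R. Haslhofer, \emph{Uniqueness and stability of singular Ricci flows in higher dimensions}, Proc. Amer. Math. Soc. 150 (2022); arXiv:2110.03412.

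\bibitem{Hu1} H. Huang, \emph{Compact manifolds of dimension $n\geq12$ with positive isotropic curvature}, arXiv:1909.12265.

\bibitem{Hu2} H. Huang, \emph{Classification of compact manifolds with positive isotropic curvature}, arXiv:2305.18154.

\bibitem{KL} B. Kleiner and J. Lott, \emph{Singular Ricci flows I}, Acta Math. 219 (2017); arXiv:1408.2271.

\bibitem{Li} Y. Li, \emph{Gromov-Hausdorff convergence of time-slices of singular Ricci flows in dimension three}, arXiv:2606.13301.

\bibitem{Mar} F. C. Marques, \emph{Deforming three-manifolds with positive scalar curvature}, Ann. of Math. 176 (2012).

\bibitem{MM} M. Micallef and J. D. Moore, \emph{Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. 127 (1988).

\bibitem{MW} M. Micallef and M. Wang, \emph{Metrics with nonnegative isotropic curvature}, Duke Math. J. 72 (1993).

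\bibitem{Pa} R. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. 11 (1960).

\bibitem{Wo} J. A. Wolf, \emph{Spaces of Constant Curvature}, 6th ed., AMS Chelsea, 2011.

\end{thebibliography}

\end{document}
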